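\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{\bfseries The clique-size threshold for the\\ Kolaitis--Pr\"omel--Rothschild theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kolaitis, Pr\"omel and Rothschild proved that, for fixed $r$, almost all $K_{r+1}$-free graphs on $n$ vertices are $r$-partite. Balogh and Samotij [\emph{Discrete Analysis}, 2020] extended this to $r\le \ln n/(121\ln\ln n)$, and the statement fails when $r$ reaches $2\log_2n$. It has remained open how fast $r$ may grow.

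We determine the threshold up to an additive error of order $\log\log n$. Let
\[
\rho(n):=2\log_2 n-2\sqrt{\frac{\log_2 n}{\ln 2}}.
\]
If $2\le r\le\rho(n)-2000\log_2\log_2n$, then almost all $K_{r+1}$-free graphs are $r$-partite. If $\rho(n)\le r\le n/(2\log_2n)$, then almost none are.

We also find the logarithmic asymptotics of the probability that $G(n,1/2)$ is $K_{r+1}$-free whenever $2\log_2n-r$ grows faster than $\log\log n$. The proof applies a weighted form of F\"uredi's stability inequality to the entropy of a random $K_{r+1}$-free graph. It uses neither containers nor the regularity lemma.
\end{abstract}

\section{Introduction}

We consider simple graphs on the labeled vertex set $[n]:=\{1,\ldots,n\}$. We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm. For a graph $G$, let $e(G)$ be its number of edges, and let $D_r(G)$ be the least number of edges whose deletion leaves an $r$-partite graph. The \emph{Tur\'an graph} $T_r(n)$ is the balanced complete $r$-partite graph of order $n$. It has at least $(1-1/r)\binom n2$ edges.

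For $r\ge2$, let $\cF(n,r)$ be the family of $K_{r+1}$-free graphs on $[n]$, and let $\cP(n,r)\subseteq\cF(n,r)$ be the family of $r$-partite graphs. Given a sequence $r=r(n)$, we say that \emph{almost all} $K_{r+1}$-free graphs are $r$-partite if $|\cP(n,r)|/|\cF(n,r)|\to1$, and that \emph{almost none} are if this ratio tends to $0$. Define the \emph{deficiency} $\tau(n,r)$ by
\[
\log|\cF(n,r)|=\bigl(1-\tau(n,r)\bigr)\binom n2 .
\]
Thus $G(n,1/2)$ is $K_{r+1}$-free with probability $2^{-\tau(n,r)\binom n2}$. Counting the subgraphs of $T_r(n)$ shows that $\tau(n,r)\le1/r$.

Erd\H{o}s, Kleitman and Rothschild \cite{EKR} proved that $\tau(n,r)\to1/r$ for fixed $r$, and that almost all triangle-free graphs are bipartite. Kolaitis, Pr\"omel and Rothschild \cite{KPR} showed that almost all $K_{r+1}$-free graphs are $r$-partite for every fixed $r$.

Cliques of growing order were treated later by the hypergraph container method. Mousset, Nenadov and Steger \cite{MNS} proved that $\tau(n,r)=(1+o(1))/r$ for $r$ up to a constant multiple of $(\log n)^{1/4}$. Balogh, Bushaw, Collares, Liu, Morris and Sharifzadeh \cite{BBCLMS} obtained the structural statement in a range of the same order. The widest range known to us is the following.

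\begin{theorem}[Balogh and Samotij \cite{BS}]
\label{thm:BS}
If $2\le r\le\ln n/(121\ln\ln n)$, then almost all $K_{r+1}$-free graphs are $r$-partite.
\end{theorem}

In the other direction, almost all graphs are $K_{r+1}$-free when $r=\lceil2\log n\rceil$, so both the counting statement and the structural statement fail there. The question of how fast $r$ may grow goes back to \cite{MNS,BBCLMS}. We state it in two forms.

\begin{problem}
\label{prob:structure}
Up to which value of $r=r(n)$ are almost all $K_{r+1}$-free graphs $r$-partite?
\end{problem}

\begin{problem}
\label{prob:count}
Up to which value of $r=r(n)$ is $\tau(n,r)=(1+o(1))/r$?
\end{problem}

The answer to both problems is governed by
\[
\rho(n):=2\log n-2\sqrt{\frac{\log n}{\ln2}}.
\]
The first theorem extends Theorem \ref{thm:BS} to $r=(2-o(1))\log n$.

\begin{theorem}
\label{thm:main}
If $2\le r\le\rho(n)-2000\log\log n$, then almost all $K_{r+1}$-free graphs are $r$-partite.
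\end{theorem}

The second theorem shows that both terms of $\rho(n)$ are correct. Beyond $\rho(n)$, the $r$-partite graphs are outnumbered by unstructured graphs of edge density slightly below $1/2$.

\begin{theorem}
\label{thm:negative}
If $\rho(n)\le r\le n/(2\log n)$, then almost none of the $K_{r+1}$-free graphs are $r$-partite.
\end{theorem}

Let the \emph{threshold} $r^*(n)$ be the least $r\ge2$ for which fewer than half of the graphs in $\cF(n,r)$ are $r$-partite. Theorems \ref{thm:main} and \ref{thm:negative} answer Problem \ref{prob:structure} in the form
\[
r^*(n)=2\log n-2\sqrt{\frac{\log n}{\ln2}}+O(\log\log n).
\]
The same arguments give the deficiency on both sides of the threshold.

\begin{theorem}
\label{thm:count}
If $r\ge2$ and $(2\log n-r)/\log\log n\to\infty$, then
\[
\tau(n,r)=(1+o(1))\min\left\{\frac1r,\ \frac{\ln2}{2}\left(\frac{2\log n-r}{r}\right)^2\right\}.
\]
\end{theorem}

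In this range, therefore, $\tau(n,r)=(1+o(1))/r$ holds precisely when $r\le\rho(n)+o(\sqrt{\log n})$. This answers Problem \ref{prob:count}.

Our approach comes from the work of Wang, Kang and Zhao \cite{WKZ} on Tur\'an-good graphs, which builds on that of Morrison, Nir, Norin, Rz\k{a}\.zewski and Wesolek \cite{MNNRW}. After bounding the number of nonneighbors of each vertex, they turn a $K_{r+1}$-free graph into $T_r(n)$ by deleting $L$ internal edges, adding $M$ crossing edges, and gaining $B$ edges through balancing. F\"uredi's stability theorem \cite{Furedi} gives $2L\le B+M$. The factor $2$ leaves room for an objective that is only approximately proportional to the number of edges.

We carry this comparison over from subgraph counts to entropy. The host is now a matrix of edge probabilities, whose support may contain large cliques, so F\"uredi's theorem cannot be quoted. Instead we adapt its proof, which rests on the degree majorization of Erd\H{o}s \cite{Erdos}, and recover $2L\le B+M$ up to a small error.

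To obtain the matrix, we reveal the edges at a few vertices and show that the remaining edges are locally almost independent. Conditioning on sampled vertices is familiar from exchangeable arrays \cite{Aldous}. Entropy increments of this kind appear in the work of Tao \cite{Tao} and of Raghavendra and Tan \cite{RT}, and Kozma and Samotij \cite{KS} used them for lower tails of fixed subgraphs. The last step, from nearly $r$-partite to $r$-partite, follows the usual division into large stars and large matchings; see \cite{BBCLMS,BMSW}.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Theorem \ref{thm:negative} in Section \ref{sec:negative}, and Theorem \ref{thm:count} in Section \ref{sec:count}. Section \ref{sec:remarks} lists two remaining questions.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

From now on, write
\[
\ell:=\log n,\qquad \kappa:=\sqrt{2/\ln2},\qquad\text{so that}\qquad \rho(n)=2\ell-\kappa\sqrt{2\ell}.
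\]
We assume that $n$ exceeds a sufficiently large absolute constant. All asymptotic estimates are uniform in $r$. Let $H(\cdot)$ denote Shannon entropy in bits, and let $h(p):=-p\log p-(1-p)\log(1-p)$. We use the expansion
\begin{equation}
\label{eq:entropy-series}
1-h\left(\frac{1-x}2\right)=\frac1{\ln2}\sum_{i\ge1}\frac{x^{2i}}{2i(2i-1)}\qquad(0\le x\le1).
\end{equation}

We also need Janson's inequality. Consider a random subset of a finite set that contains each element $e$ independently with probability $p_e$, and write $p(S):=\prod_{e\in S}p_e$.

\begin{theorem}[Janson \cite{Janson}]
\label{thm:Janson}
Let $S_1,\ldots,S_a$ be nonempty sets, not necessarily distinct. Define $\mu:=\sum_ip(S_i)$ and $\overline\Delta:=\sum p(S_i\cup S_j)$, where the second sum is over all ordered pairs $(i,j)$ with $S_i\cap S_j\ne\varnothing$, including $i=j$. If $\mu>0$, then the random subset contains none of the $S_i$ with probability at most $\exp(-\mu^2/(2\overline\Delta))$.
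\end{theorem}

Let $\nu$ be a probability distribution on nonempty sets $S$ with $p(S)>0$. Listing each $S$ exactly $\lceil b\nu(S)/p(S)\rceil$ times and letting $b\to\infty$ gives
\begin{equation}
\label{eq:Janson}
\Prb(\text{no set in the support of $\nu$ is present})\le \exp\left(-\frac1{2\Delta}\right),
\qquad
\Delta:=\sum_{S\cap S'\ne\varnothing}\frac{\nu(S)\nu(S')}{p(S\cap S')}.
\end{equation}

\subsection{The weighted comparison}

In this subsection, fix $r\ge2$ and real numbers $0<\theta\le1/r$ and $m\ge1$. Theorem \ref{thm:main} needs only $\theta=1/r$; smaller values are used for Theorem \ref{thm:count}.

A \emph{cost function} on a finite set $V$ is a symmetric map $c:V\times V\to[0,1]$ with $c(v,v)=1$ for every $v$. One may think of cost $0$ as an edge and cost $1$ as a nonedge. Write $c(v,A):=\sum_{z\in A}c(v,z)$ and $c(A,A'):=\sum_{v\in A}c(v,A')$. For $W\subseteq V$, let $D_r(c,W)$ be the minimum, over all partitions of $W$ into $r$ possibly empty parts, of the sum of $1-c(v,z)$ over the unordered pairs lying within a part.

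A sequence $(v_1,\ldots,v_{r+1})$ in $V$ is \emph{admissible} if $c(v_i,v_j)<1$ for all $i<j$, and
\begin{equation}
\label{eq:admissible}
\sum_{i<j}c(v_i,v_j)\le\left(j-\frac12\right)\theta\quad(1\le j\le r),
\qquad
\sum_{i\le r}c(v_i,v_{r+1})\le2.
\end{equation}
In particular, its terms are distinct. A sequence of length $r+1$ is \emph{rich} if it is admissible. Recursively, a sequence of length at most $r$ is \emph{rich} if at least $m$ vertices of $V$ can be appended to it to give a rich sequence. We call $c$ \emph{poor} if the empty sequence is not rich. This property replaces $K_{r+1}$-freeness.

We first treat sets in which every vertex has small total cost.

\begin{lemma}
\label{lem:regular}
Let $c$ be poor, and let $\alpha\le\theta/(4r)$ be a real number. Suppose that $W\subseteq V$ has size $N\ge4rm$ and that $c(v,W)\le(\theta+\alpha)N$ for every $v\in W$. Define
\[
\xi:=r(\theta+\alpha)-1+\frac{2m}N.
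\]
Then $\xi\ge0$. If moreover $\theta=1/r$ and $\alpha\ge0$, then $D_r(c,W)\le4r\xi N^2$.
\end{lemma}

\begin{proof}
We choose $v_1,\ldots,v_r\in W$ so that no initial segment is rich. For $0\le j\le r$, write
\[
f_j(z):=\sum_{i\le j}c(z,v_i),
\qquad
U_j:=\{z\in W: c(z,v_i)<1\text{ for all }i\le j\}.
\]
Suppose that $v_1,\ldots,v_{j-1}$ have been chosen. Let $E_j$ consist of the vertices $z\in W$ such that $f_{j-1}(z)\le(j-1/2)\theta$ and $(v_1,\ldots,v_{j-1},z)$ is not rich. The average of $f_{j-1}$ over $W$ is at most $(j-1)(\theta+\alpha)\le(j-3/4)\theta$. By Markov's inequality, at least $N/(4j-2)>m$ vertices satisfy the first condition. Fewer than $m$ vertices violate the second, so $E_j\ne\varnothing$. Choose $v_j\in E_j$ minimizing $c(v_j,U_{j-1})$.

Define $A_j:=U_{j-1}\setminus U_j$ and $R:=U_r$. These sets partition $W$, and $c(z,v_j)=1$ for all $z\in A_j$. Hence every term of
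\[
Z:=\sum_{z\in W\setminus R}\bigl(f_r(z)-1\bigr)
\]
is nonnegative. Since $(r-1/2)\theta<1$, all pairs among $v_1,\ldots,v_r$ have cost less than $1$. Thus each $z\in R$ with $f_r(z)\le2$ completes an admissible sequence, and there are fewer than $m$ such vertices. It follows that
\[
r(\theta+\alpha)N\ge\sum_{z\in W}f_r(z)\ge (N-|R|)+Z+2(|R|-m).
\]
Equivalently,
\begin{equation}
\label{eq:leftover}
Z+|R|\le\xi N,
\end{equation}
and so $\xi\ge0$.

Now let $\theta=1/r$ and $\alpha\ge0$. Then $\alpha\le\xi/r$ and $m\le\xi N/2$. Define the deletion, completion and balancing terms by
\[
L:=\frac12\sum_{j}\bigl(|A_j|^2-c(A_j,A_j)\bigr),
\quad
M:=\sum_{i<j}c(A_i,A_j),
\quad
B:=\frac12\left(\sum_j|A_j|^2-\frac{(N-|R|)^2}{r}\right).
\]
All three are nonnegative. If $z\in A_j\cap E_j$, then the choice of $v_j$ gives $c(z,U_{j-1})\ge c(v_j,U_{j-1})\ge|A_j|$. Therefore
\begin{equation}
\label{eq:majorization}
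|A_j|-c(z,A_j)\le c(z,U_j)\le\sum_{i>j}c(z,A_i)+|R|.
\end{equation}
If $z\in A_j\setminus E_j$, then either $(v_1,\ldots,v_{j-1},z)$ is rich, or $f_r(z)-1\ge f_{j-1}(z)>1/(2r)$. Over all $j$, there are at most $rm+2rZ$ such vertices, and for each of them the left side of \eqref{eq:majorization} is at most $N$. Summing over $z\in W\setminus R$ and using \eqref{eq:leftover}, we obtain
\begin{equation}
\label{eq:Furedi}
2L\le M+(|R|+2rZ+rm)N\le B+M+3r\xi N^2.
\end{equation}

On the other hand,
\[
\left(\frac1r+\alpha\right)N^2\ge c(W\setminus R,W\setminus R)=\frac{(N-|R|)^2}r+2(B+M-L).
\]
Hence $2(B+M-L)\le\alpha N^2+2|R|N/r\le2\xi N^2$. Together with \eqref{eq:Furedi}, this gives $L\le(3r+1)\xi N^2$. Adding $R$ to $A_1$ creates at most $|R|N\le\xi N^2$ internal pairs. Thus $D_r(c,W)\le(3r+2)\xi N^2\le4r\xi N^2$.
\end{proof}

We next remove the assumption on individual vertices.

\begin{lemma}
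\label{lem:comparison}
Let $c$ be a poor cost function on a set $V$ of size $n_1$. Suppose that $0<\eps\le\theta/(8r)$ and $m\le\eps^4n_1/4$, and define
\[
Y:=c(V,V)-\theta n_1^2+2\eps^2n_1^2.
\]
Then $Y\ge0$. If moreover $\theta=1/r$, then $D_r(c,V)\le Y/\eps+12r^2\eps n_1^2$.
\end{lemma}

\begin{proof}
For $\lambda\ge0$, define $\Phi_\lambda(W):=c(W,W)-\lambda|W|^2$. Suppose that $W$ minimizes $\Phi_\lambda$ among the subsets of some set. For $v\in W$, comparison with $W\setminus\{v\}$ gives $2c(v,W)-1\le\lambda(2|W|-1)$, and hence
\begin{equation}
\label{eq:local}
c(v,W)\le\lambda|W|+\frac12.
\end{equation}

We claim that every $V'\subseteq V$ satisfies
\begin{equation}
\label{eq:Turan}
c(V',V')\ge\theta|V'|^2-2\eps^2n_1^2.
\end{equation}
Take $\lambda:=\theta-\eps^2$, let $W$ minimize $\Phi_\lambda$ among the subsets of $V'$, and put $N:=|W|$. Suppose that $N\ge\eps^2n_1$. Then $N\ge4m/\eps^2\ge4rm$, and \eqref{eq:local} allows us to apply Lemma \ref{lem:regular} with $\alpha=-\eps^2/2$. But in this case $\xi\le-r\eps^2/2+\eps^2/2<0$, a contradiction. Hence $N<\eps^2n_1$, and $\Phi_\lambda(V')\ge\Phi_\lambda(W)\ge-\eps^4n_1^2$. This proves \eqref{eq:Turan}. In particular, $Y\ge0$.

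Now let $\theta=1/r$. Take $\lambda:=1/r+\eps$, let $W$ minimize $\Phi_\lambda$ among the subsets of $V$, and again put $N:=|W|$. The inequality $\Phi_\lambda(W)\le\Phi_\lambda(V)$ and \eqref{eq:Turan} for $W$ give
\[
n_1^2-N^2\le Y/\eps.
\]
If $N<n_1/2$, then $Y/\eps\ge\binom{n_1}2$ and there is nothing to prove. Otherwise, by \eqref{eq:local}, Lemma \ref{lem:regular} applies with $\alpha=2\eps$ and $\xi\le2r\eps+\eps^4\le3r\eps$. It gives $D_r(c,W)\le12r^2\eps n_1^2$. At most $n_1^2-N^2$ pairs of $V$ are not contained in $W$, and the lemma follows.
\end{proof}

\subsection{The approximate conclusion}

A nonempty family $\cT$ of sequences, each consisting of $k$ distinct vertices, is \emph{$m$-branching} if the following holds. Every proper initial segment of a member of $\cT$, including the empty one, has at least $m$ one-vertex extensions that are initial segments of members of $\cT$. Given edge probabilities $(p_e)$ and a vertex set $J$, let $p[J]$ be the product of $p_e$ over all pairs $e\subseteq J$.

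\begin{lemma}
\label{lem:branching}
Let $2\le k\le3\ell$, let $0<\eta\le1$, and let $\cT$ be an $m$-branching family of $k$-term sequences in $[n]$. Let $y\ge0$ satisfy
\[
j_*:=2\log(m/k^2)-y\ge\max\{k+3,\ 3\ell/2\}.
\]
Suppose that the vertex set $K$ of every member of $\cT$ satisfies $p_e\ge\eta$ for all pairs $e\subseteq K$, and $\log(1/p[J])\le|J|(|J|+y)/2$ for all $J\subseteq K$. If edges appear independently with probabilities $p_e$, then
\[
\Prb(\text{no member of $\cT$ spans a clique})\le\exp\left(-\frac{\eta m^2}{4k^4}\right).
\]
\end{lemma}

\begin{proof}
Generate a member of $\cT$ one vertex at a time, choosing uniformly among the available extensions. Let $\nu$ be the distribution of the edge set of the resulting clique. A given set of $j$ vertices can be assigned positions in at most $k^j$ ways, so it is contained in this clique with probability at most $(k/m)^j$. A fixed clique has at most $k^j$ vertex subsets of size $j$, and two cliques share an edge only if they share at least two vertices. Hence the quantity $\Delta$ in \eqref{eq:Janson} satisfies
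\[
\Delta\le\frac{k^4}{\eta m^2}+\sum_{j=3}^k\left(\frac{k^2}m\right)^j2^{j(j+y)/2}
=\frac{k^4}{\eta m^2}+\sum_{j=3}^k2^{-j(j_*-j)/2}.
\]
For $3\le j\le j_*-3$, we have $j(j_*-j)\ge3(j_*-3)$. The last sum is therefore $O(\ell n^{-9/4})$, which is at most $n^{-2}\le m^{-2}$. Thus $\Delta\le2k^4/(\eta m^2)$, and \eqref{eq:Janson} gives the result.
\end{proof}

Given $0<\eta\le1/2$ and probabilities $p_e\in[0,1/2]$ on the pairs of $V$, define a cost function by
\begin{equation}
\label{eq:cost}
c(v,z):=
\begin{cases}
1-h(p_{vz}),&\text{if $v\ne z$ and $p_{vz}\ge\eta$},\\
1,&\text{otherwise}.
\end{cases}
\end{equation}
The next lemma shows that admissible sequences meet the hypotheses of Lemma \ref{lem:branching}. It is the source of the second term of $\rho(n)$.

\begin{lemma}
\label{lem:cheap}
Let $K$ be the vertex set of a sequence that is admissible for \eqref{eq:cost}. Then $p_e\ge\eta$ for every pair $e\subseteq K$, and every $j$-element set $J\subseteq K$ satisfies
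\[
\log\frac1{p[J]}\le\frac j2\left(j+\kappa r\sqrt\theta+2\kappa+8\log\frac1\eta\right).
\]
\end{lemma}

\begin{proof}
Every pair in $K$ has cost less than $1$, which gives the first assertion. Let $\eta\le p\le1/2$, and write $x:=1-2p$ and $b:=1-h(p)$. By \eqref{eq:entropy-series}, $x^2\le2b\ln2$. Moreover,
\[
\ln\frac1{2p}=\sum_{i\ge1}\frac{x^i}i\le x+x^2\left(\frac12+\ln\frac1{2p}\right)\le x+x^2\ln\frac1p.
\]
Dividing by $\ln2$ gives
\begin{equation}
\label{eq:one-pair}
\log\frac1p\le1+\kappa\sqrt b+2b\log\frac1\eta.
\end{equation}
Let $\sigma$ be the total cost of the unordered pairs in $J$. By \eqref{eq:admissible}, we have both $\sigma\le2j$ and $\sigma\le r^2\theta/2+2$. By the Cauchy--Schwarz inequality, the square roots of these costs sum to at most
\[
\sqrt{\binom j2\sigma}\le\frac j2\sqrt{r^2\theta+4}\le\frac j2\bigl(r\sqrt\theta+2\bigr).
\]
Summing \eqref{eq:one-pair} over the pairs in $J$ completes the proof.
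\end{proof}

We now obtain the probabilities $p_e$. Let $G$ be a uniformly random member of $\cF(n,r)$, and let $G_e$ be the indicator that the pair $e$ is an edge. For $S\subseteq[n]$, let $X_S$ be the list of the variables $G_e$ over all pairs $e$ meeting $S$.

\begin{lemma}
\label{lem:conditioning}
Let $u\ge2$ and $q\ge1$ be integers with $qu\le n-2$. There is an integer $0\le t\le qu$ with the following properties. Put $V:=[n]\setminus[t]$, and put $p_e:=\Prb(G_e=1\mid X_{[t]})$ for each pair $e\subseteq V$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item We have $p_e\le1/2$ and $\E(1-h(p_e))\le\tau(n,r)+2t/(n-1)$.
\item For $U\subseteq V$, let $\pi(U)$ be the probability that a graph on $U$ with independent edges of probabilities $p_e$ is $K_{r+1}$-free. If $|U|=u$, then $\E\log(1/\pi(U))\le u^2/(2q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le s\le n-2$, define $a_s:=H(G_e\mid X_S)$, where $|S|=s$ and $e\cap S=\varnothing$. The distribution of $G$ is invariant under permutations of $[n]$, so $a_s$ does not depend on the choice of $S$ and $e$. The sequence $(a_s)$ is nonincreasing and lies in $[0,1]$. Hence some $t\in\{0,u,\ldots,(q-1)u\}$ satisfies $a_t-a_{t+u}\le1/q$.

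Deleting an edge $e\subseteq V$ preserves both $K_{r+1}$-freeness and $X_{[t]}$, so $p_e\le1/2$. We have $\E h(p_e)=a_t$, and subadditivity of entropy gives
\[
\bigl(1-\tau(n,r)\bigr)\binom n2=H(G)\le tn+\binom n2a_t.
\]
This proves (i).

For (ii), fix a pair $e\subseteq U$. Every other pair in $U$ meets $U\setminus e$. Thus $X_{[t]}$ and the indicators of all these other pairs are determined by $X_S$, where $S:=[t]\cup(U\setminus e)$. The chain rule gives
\begin{equation}
\label{eq:chain}
H(G[U]\mid X_{[t]})\ge\binom u2a_{t+u-2}\ge\binom u2a_{t+u}.
\end{equation}
Fix a value of $X_{[t]}$. Let $Q$ be the conditional distribution of $G[U]$, and let $P$ be the product distribution with the same marginals $p_e$. Since $Q$ is supported on $K_{r+1}$-free graphs, Jensen's inequality gives
\[
\sum_{e\subseteq U}h(p_e)-H(Q)=-\sum_{F:\,Q(F)>0}Q(F)\log\frac{P(F)}{Q(F)}\ge\log\frac1{\pi(U)}.
\]
By \eqref{eq:chain}, the expectation of the left side is at most $\binom u2(a_t-a_{t+u})\le u^2/(2q)$.
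\end{proof}

Lemma \ref{lem:conditioning} says that $\pi(U)$ is rarely very small. Lemma \ref{lem:branching} then forces the cost function to be poor, so that the weighted comparison applies.

\begin{lemma}
\label{lem:approximate}
Suppose that $r\ge2$, that $\ell^{-2}\le\theta\le1/r$, and that
\begin{equation}
\label{eq:range}
r+\kappa r\sqrt\theta\le2\ell-2000\log\ell.
\end{equation}
Then $\tau(n,r)\ge\theta-4\ell^{-48}$. If moreover $\theta=1/r$, then $\E D_r(G)\le56n^2/\ell^{22}$.
\end{lemma}

\begin{proof}
Note that $r\le2\ell$. Define
\[
\eps:=\ell^{-24},\qquad \eta:=\eps^3,\qquad m:=\eps^5n,\qquad q:=\lceil\eps^{-16}\rceil,\qquad u:=\lfloor\eps^{20}n\rfloor.
\]
Take $t$, $V$ and $(p_e)$ from Lemma \ref{lem:conditioning}, and put $n_1:=|V|$. Then $t\le\eps^3n$. Let $c$ be the cost function \eqref{eq:cost}, and let $\cE$ be the event that $c$ is poor for the parameters $\theta$ and $m$. Both depend only on $X_{[t]}$. We first show that
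\begin{equation}
\label{eq:poor}
\Prb(\cE)\ge1-\eps^2.
\end{equation}

Fix a value of $X_{[t]}$ for which $\cE$ fails, and let $U$ be a uniformly random $u$-subset of $V$. Each rich sequence of length at most $r$ has at least $\eps^5n$ vertices that extend it to a rich sequence. By the Chernoff bound for the hypergeometric distribution, $U$ contains fewer than $m':=\eps^5u/2$ of them with probability at most $\exp(-\eps^5u/8)$. There are at most $n^{r+1}=2^{O(\ell^2)}$ sequences to consider, so with probability at least $1/2$ this happens for none of them. In that case, the sequences of length $k:=r+1$ in $U$ all of whose initial segments are rich form an $m'$-branching family of admissible sequences.

By Lemma \ref{lem:cheap}, this family satisfies the probability conditions of Lemma \ref{lem:branching} with $y:=\kappa r\sqrt\theta+577\log\ell$. Since $m'/k^2\ge\eps^{26}n$, we have
\[
2\log(m'/k^2)-y\ge2\ell-\kappa r\sqrt\theta-1825\log\ell.
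\]
The right side is at least $k+3$ by \eqref{eq:range}, and it is at least $3\ell/2$ because $r\sqrt\theta\le\sqrt{2\ell}$. Lemma \ref{lem:branching} now gives
\[
\log\frac1{\pi(U)}\ge\frac{\eta(m')^2}{4k^4}=\frac{\eps^{13}u^2}{16k^4}\ge\eps^{14}u^2.
\]
Averaging Lemma \ref{lem:conditioning}(ii) over $U$, we obtain $(1-\Prb(\cE))\eps^{14}u^2/2\le u^2/(2q)$. This proves \eqref{eq:poor}.

Write $\tau:=\tau(n,r)$. For $v\ne z$, we have $c(v,z)\le1-h(p_{vz})+h(\eta)$. Lemma \ref{lem:conditioning}(i) therefore gives
\[
\E c(V,V)\le n_1+\bigl(\tau+3\eps^3+h(\eps^3)\bigr)n_1^2\le(\tau+\eps^2)n_1^2.
\]
Let $Y$ be as in Lemma \ref{lem:comparison}. The hypotheses of that lemma hold on $\cE$, so $Y\ge0$ there. Also $Y\ge-n_1^2$ always. By \eqref{eq:poor},
\begin{equation}
\label{eq:mean-Y}
0\le\E(Y\mathbf 1_{\cE})\le\E Y+\eps^2n_1^2\le(\tau-\theta+4\eps^2)n_1^2.
\end{equation}
This proves the first assertion.

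Now let $\theta=1/r$. Since $\tau\le1/r$, \eqref{eq:mean-Y} gives $\E(Y\mathbf 1_{\cE})\le4\eps^2n^2$. Given $X_{[t]}$, choose a partition of $V$ attaining $D_r(c,V)$, and add $[t]$ to one part. Since $p\le h(p)$ on $[0,1/2]$, we have $p_{vz}\le1-c(v,z)+\eta$. Hence
\[
\E\bigl(D_r(G)\mid X_{[t]}\bigr)\le D_r(c,V)+\eta n^2+tn.
\]
Using Lemma \ref{lem:comparison} on $\cE$ and the bound $D_r(G)\le n^2$ outside $\cE$, we conclude that
\[
\E D_r(G)\le(4\eps+12r^2\eps+2\eps^3+\eps^2)n^2\le14r^2\eps n^2\le\frac{56n^2}{\ell^{22}}.\qedhere
\]
\end{proof}

\subsection{The exact conclusion}

Assume that $2\le r\le\rho(n)-2000\log\ell$. Since $\kappa\sqrt r\le\kappa\sqrt{2\ell}$, condition \eqref{eq:range} holds with $\theta=1/r$. By Lemma \ref{lem:approximate} and Markov's inequality, all but a fraction $56/\ell^2$ of the graphs $G\in\cF(n,r)$ satisfy $D_r(G)\le n^2/\ell^{20}$. It remains to show that
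\[
\cF':=\{G\in\cF(n,r):1\le D_r(G)\le n^2/\ell^{20}\}
\]
has size $o(|\cP(n,r)|)$.

For an ordered partition $\Pi=(A_1,\ldots,A_r)$ of $[n]$, let $K_\Pi$ be the complete multipartite graph with these parts, and let $\Gamma_\Pi$ be a uniformly random spanning subgraph of $K_\Pi$. Call $\Pi$ \emph{balanced} if every part has at least $n/(2r)$ vertices.

\begin{lemma}
\label{lem:unique}
We have $\sum_{\Pi\text{ balanced}}2^{e(K_\Pi)}\le2\,r!\,|\cP(n,r)|$.
\end{lemma}

\begin{proof}
Fix a balanced $\Pi$ and put $s:=\lceil3\ell\rceil$. With probability at least
\[
1-n^{2s}2^{-s^2}-nr\exp\bigl(-n/(32r)\bigr)\ge\frac12,
\]
the graph $\Gamma_\Pi$ has the following two properties. Any two $s$-sets in different parts are joined by an edge, and every vertex has at least $n/(8r)$ neighbors in each part other than its own.

Consider a proper $r$-coloring of such a graph. Every part has a color that occurs in it at least $s$ times, and no color does so in two parts. Each part therefore has exactly one such color, and these colors are distinct. This color covers all but at most $rs<n/(8r)$ vertices of the part. By the second property, every vertex is adjacent to the main color of each other part, and so it receives the main color of its own part. Thus the graph determines $\Pi$ up to the order of the parts, and the lemma follows.
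\end{proof}

Call $\Pi$ \emph{optimal} for $G$ if exactly $D_r(G)$ edges of $G$ lie within its parts. Let $\mathcal I(\Pi)$ be the family of graphs $I$ with $1\le e(I)\le n^2/\ell^{20}$ whose edges all lie within parts of $\Pi$. Then
\begin{equation}
\label{eq:internal}
|\mathcal I(\Pi)|\le 2^{2n^2/\ell^{19}}.
\end{equation}

\begin{lemma}
\label{lem:exact}
Every balanced partition $\Pi$ is optimal for at most $2\exp(-n/\ell^6)\,2^{e(K_\Pi)}$ graphs in $\cF'$.
\end{lemma}

\begin{proof}
For $I\in\mathcal I(\Pi)$, let $\beta(I)$ be the probability that $I\cup\Gamma_\Pi$ is $K_{r+1}$-free and has $\Pi$ as an optimal partition. We must show that $\sum_I\beta(I)\le2\exp(-n/\ell^6)$. Put $d:=\lceil n/\ell^7\rceil$.

Suppose first that $I$ has a vertex $v$ of degree at least $d$, and expose the edges of $\Gamma_\Pi$ at $v$. If $\Pi$ is to be optimal, then $v$ must have at least $d$ neighbors in every part, since otherwise moving $v$ would reduce the number of internal edges. The transversals of these $r$ neighborhoods form a $d$-branching family, and none of them may span a clique. Lemma \ref{lem:branching} applies with $k=r$, $\eta=1/2$ and $y=0$, because $2\log(d/r^2)\ge2\ell-18\log\ell-4$. Hence
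\[
\beta(I)\le\exp\left(-\frac{d^2}{8r^4}\right)\le\exp\left(-\frac{n^2}{128\ell^{18}}\right).
\]
By \eqref{eq:internal}, these graphs $I$ contribute at most $\exp(-n)$ in total.

Suppose next that all degrees of $I$ are less than $d$, and let $s\ge1$ be the size of a maximum matching in $I$. The $2s$ vertices of this matching meet every edge of $I$. For given $s$, the number of choices for $I$ is therefore at most
\begin{equation}
\label{eq:matching-count}
n^{2s(d+1)}\le2^{3sn/\ell^6}.
\end{equation}
Some part, say $A_1$, contains $s'\ge s/r$ edges of the matching. Choose one of these edges and one vertex from each of $A_2,\ldots,A_r$, all uniformly and independently. Let $\nu$ be the distribution of the set of crossing pairs among the $r+1$ chosen vertices. If any set in the support of $\nu$ lies in $\Gamma_\Pi$, then $I\cup\Gamma_\Pi$ contains $K_{r+1}$.

Two independent choices share exactly $i$ vertices outside $A_1$ with probability at most $(2r^2/n)^i$. Independently of this, they use the same matching edge with probability $1/s'$. They share $\binom i2+2i$ crossing pairs if they use the same matching edge, and $\binom i2$ otherwise. Hence the quantity $\Delta$ in \eqref{eq:Janson} satisfies
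\[
\Delta\le\sum_{i=2}^{r-1}b_i+\frac1{s'}\sum_{i=1}^{r-1}b_i,
\qquad
b_i:=\left(\frac{8r^2}n\right)^i2^{\binom i2}.
\]
Here $b_1=8r^2/n$ and $b_2=128r^4/n^2$. In general, $b_i=2^{-i(i_*-i)/2}$, where $i_*:=2\log(n/(8r^2))+1$. Since $i_*=(2-o(1))\ell$ and $i_*\ge r+3$, we have $b_i\le n^{-3+o(1)}$ for $3\le i<r$. Using $s'\le n/2$, we obtain
\[
\Delta\le\frac{129r^4}{n^2}+\frac{9r^2}{s'n}\le\frac{70r^4}{s'n}\le\frac{70r^5}{sn}.
\]
Since $r\le2\ell$, \eqref{eq:Janson} gives $\beta(I)\le\exp(-sn/(4480\ell^5))$. Multiplying by \eqref{eq:matching-count} and summing over $s\ge1$ gives at most $\exp(-n/\ell^6)$, as required.
\end{proof}

By Lemmas \ref{lem:unique} and \ref{lem:exact}, the number of graphs in $\cF'$ with a balanced optimal partition is at most
\[
4\,r!\exp(-n/\ell^6)\,|\cP(n,r)|=o(|\cP(n,r)|).
\]
If $\Pi$ is not balanced, then
\[
e(K_\Pi)=\left(1-\frac1r\right)\frac{n^2}2-\frac12\sum_{i=1}^r\left(|A_i|-\frac nr\right)^2
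\le\left(1-\frac1r\right)\binom n2+\frac n2-\frac{n^2}{32\ell^2}.
\]
We also have $|\cP(n,r)|\ge2^{(1-1/r)\binom n2}$. By \eqref{eq:internal}, the number of graphs in $\cF'$ with an unbalanced optimal partition is therefore at most
\[
r^n\,2^{2n^2/\ell^{19}+n/2-n^2/(32\ell^2)}\,|\cP(n,r)|=o(|\cP(n,r)|).
\]
Thus $|\cF'|=o(|\cP(n,r)|)$, and Theorem \ref{thm:main} follows.\qed

\section{Proof of Theorem \ref{thm:negative}}
\label{sec:negative}

We count graphs whose density is just low enough for $K_{r+1}$ to be unlikely.

\begin{lemma}
\label{lem:unstructured}
Suppose that $\rho(n)\le r\le2\ell-10$, and put $s:=2\ell-r-10$. Then
\[
\tau(n,r)\le\bigl(1+O(1/r)\bigr)\frac{s^2}{\kappa^2r^2}+O(\ell/n^2).
\]
\end{lemma}

\begin{proof}
Define $x:=(s\ln2)/r$ and $p:=(1-x)/2$. Then $x=O(r^{-1/2})$ and $\log(1/p)\ge1+s/r$, so $p^{r/2}\le32/n$. In a uniformly random graph with $\lfloor p\binom n2\rfloor$ edges, the expected number of copies of $K_{r+1}$ is at most
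\begin{equation}
\label{eq:first-moment}
\binom n{r+1}p^{\binom{r+1}2}\le\left(\frac{3np^{r/2}}{r+1}\right)^{r+1}\le\left(\frac{96}{r+1}\right)^{r+1}\le\frac12.
\end{equation}
At least half of the graphs with this number of edges are therefore $K_{r+1}$-free. Hence $\log|\cF(n,r)|\ge h(p)\binom n2-O(\ell)$. By \eqref{eq:entropy-series},
\[
1-h(p)=\bigl(1+O(x^2)\bigr)\frac{x^2}{2\ln2}=\bigl(1+O(1/r)\bigr)\frac{s^2}{\kappa^2r^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Choosing a partition and then the crossing edges gives
\begin{equation}
\label{eq:partite-upper}
|\cP(n,r)|\le r^n2^{(1-1/r)n^2/2}.
\end{equation}
Suppose first that $\rho(n)\le r\le2\ell-10$. Then
\[
\kappa\sqrt{2\ell}-\kappa\sqrt r=\frac{\kappa(2\ell-r)}{\sqrt{2\ell}+\sqrt r}\le\kappa^2<3,
\]
so $0\le s\le\kappa\sqrt r-7$ in Lemma \ref{lem:unstructured}. Since $7/\kappa>4$, that lemma gives $\tau(n,r)\le1/r-r^{-3/2}$. By \eqref{eq:partite-upper},
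\[
\frac{|\cP(n,r)|}{|\cF(n,r)|}\le r^n\,2^{n/2-r^{-3/2}\binom n2}=o(1).
\]

Now suppose that $2\ell-10<r\le n/(2\ell)$. Then \eqref{eq:first-moment} holds with $p=1/2$, so $G(n,1/2)$ is $K_{r+1}$-free with probability at least $1/2$. Again by \eqref{eq:partite-upper},
\[
\frac{|\cP(n,r)|}{|\cF(n,r)|}\le2r^n\,2^{n/2-n^2/(2r)}\le2\left(\frac{\sqrt2\,r}n\right)^n=o(1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:count}}
\label{sec:count}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The minimum in the statement equals
\[
\theta_0:=\min\left\{\frac1r,\ \left(\frac{2\ell-r}{\kappa r}\right)^2\right\}.
\]
For the lower bound, define
\[
\theta:=\min\left\{\frac1r,\ \left(\frac{2\ell-r-2000\log\ell}{\kappa r}\right)^2\right\}.
\]
Since $(2\ell-r)/\log\ell\to\infty$, we have $\theta=(1-o(1))\theta_0$. For large $n$, we also have $\theta\ge\ell^{-2}$, and \eqref{eq:range} holds. Lemma \ref{lem:approximate} gives $\tau(n,r)\ge\theta-4\ell^{-48}=(1-o(1))\theta_0$.

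For the upper bound, recall that $\tau(n,r)\le1/r$. If $\theta_0<1/r$, then $2\ell-r<\kappa\sqrt r\le\kappa\sqrt{2\ell}$, so $r>\rho(n)$. In this case Lemma \ref{lem:unstructured} gives $\tau(n,r)\le(1+o(1))\theta_0$.
\end{proof}

\section{Concluding remarks}
\label{sec:remarks}

We have not optimized the constant $2000$. The error of order $\log\log n$ has two sources. The cliques are found in a set whose size is $n$ divided by a power of $\log n$, and some of their edges may have probability as small as a negative power of $\log n$. On the other side, \eqref{eq:first-moment} has a spare factor of order $r$ for each vertex of the clique. This suggests a third term for the threshold.

\begin{problem}
Is $r^*(n)=\rho(n)-2\log\log n+O(1)$?
\end{problem}

Above the threshold, and in the range of Theorem \ref{thm:count}, lowering the edge density uniformly attains the deficiency to first order. Our argument does not show that a typical $K_{r+1}$-free graph arises in this way.

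\begin{problem}
Suppose that $r\ge\rho(n)$ and $(2\log n-r)/\log\log n\to\infty$. Do almost all $K_{r+1}$-free graphs have edge density
\[
\frac12-(1+o(1))\,\frac{\ln2}2\cdot\frac{2\log n-r}{r}\,?
\]
\end{problem}

\end{document}
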